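\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pu}{\mathbb{P}^1}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb C)}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb C)}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Bif}{\mathrm{Bif}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Esp}{\mathbf E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{Supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}

\title[Dimension and rigidity of bifurcation currents]{Dimension, singularity and rigidity of bifurcation currents for M\"obius groups}
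\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deroin and Dujardin attached a bifurcation current to a holomorphic family of representations of a group $G$ into $\PSL$ and a random walk on $G$. Its support does not depend on the walk, and they asked how the current itself does. We study this question for finitely supported walks, with entropy $h$ and Lyapunov exponent $\chi$. We prove that the current is singular wherever $h<2\chi$. In algebraic families containing a stable representation, its transverse dimension equals $\min(2,h/\chi)$ at a dense set of parameters. As a consequence, on a dense open subset of the singular region, two bifurcation currents are locally either proportional or mutually singular.

We also answer four more of their questions for such walks. On the representation variety of a closed surface group the current is never absolutely continuous, and its measure class is never invariant under the mapping class group. In every family the boundary of the bifurcation locus carries no mass. In one-parameter families, the solutions of $\tr^2=4$ for a long random word are all parabolic.
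\end{abstract}

\maketitle

\section{Introduction}

Bifurcation currents make it possible to speak of a typical bifurcation in a holomorphic family of dynamical systems. For rational maps they go back to DeMarco \cite{demarco}. In the quadratic family the current is the harmonic measure of the Mandelbrot set. It has dimension one by Makarov's theorem \cite{makarov}, and near a typical point the parameter plane resembles the dynamical plane \cite{graczyk}. The aim of this paper is to build a local theory of this kind for M\"obius groups.

\medskip

Let $G$ be a finitely generated group, and $(\rho_\la)_{\la\in\La}$ a holomorphic family of non-elementary representations of $G$ into $\PSL$. Let $\mu$ be a \emph{finitely supported} probability measure whose support generates $G$ as a semigroup. The Lyapunov exponent
$$\chi(\la)=\lim_{n\to\infty}\frac1n\int\log\norm{\rho_\la(g)}d\mu^n(g)$$
is positive, continuous and plurisubharmonic. Deroin and Dujardin \cite{dd} defined the bifurcation current $T_\mu=dd^c\chi$. They proved that its support is the bifurcation locus $\Bif$, and that it governs the distribution of accidental parabolics. In \cite[\S5.2]{dd} they single out the dependence of $T_\mu$ on $\mu$ as the main problem left open, and ask in particular whether these currents are mutually singular or absolutely continuous. Here and below, such notions refer to trace measures.

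We shall see that the relevant quantity is
$$\dd_\mu(\la)=\frac{h_\mu}{\chi(\la)},$$
where $h_\mu=h$ is the entropy of the random walk on $G$. Let $\nu_\la$ and $\check\nu_\la$ be the stationary measures on $\pu$ of the walk and of the reflected walk.

Say that $T_\mu$ has \emph{transverse dimension between $s$ and $s'$} on an open set $U$ if, on every holomorphic disk in $U$, every non-zero compactly supported measure dominated by the slice of $T_\mu$ has lower entropy dimension at least $s$ and upper entropy dimension at most $s'$. Say that it has transverse dimension $s$ \emph{at} $\la_0$ if, for every $\e>0$, the transverse dimension is between $s-\e$ and $s+\e$ near $\la_0$. A non-elementary representation is called \emph{Zariski dense} if it preserves no circle.

\begin{theo}\label{theo:dim}
Let $\la_0\in\La$ and $\e>0$. There is a neighborhood of $\la_0$ on which the transverse dimension of $T_\mu$ is
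\begin{enumerate}
\item at most $\dd_\mu(\la_0)+\e$;
\item at least $\min(2,\dim\nu_{\la_0}+\dim\check\nu_{\la_0})-\e$, provided $\rho_{\la_0}$ is Zariski dense.
\end{enumerate}
In particular $T_\mu$ is singular with respect to Lebesgue measure on $\{\dd_\mu<2\}$. If $\rho_{\la_0}$ is Zariski dense, faithful, and either discrete or defined over $\Qbar$, then the transverse dimension at $\la_0$ is $\min(2,\dd_\mu(\la_0))$.
\end{theo}

The formula has a simple explanation. At a typical parameter for $T_\mu$, the two halves of a bi-infinite random word converge to the same point of $\pu$. The $2k$ central letters carry entropy $2hk$, and they locate the parameter within $e^{-2\chi k}$. Given these letters, the parameter is nearly an affine function of the difference between the two limit points. So at small scales $T_\mu$ looks like a convolution of $\nu_\la$ with $\check\nu_\la$.

\medskip

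Since the dimension recovers $\chi/h$, and $\chi$ recovers the current, Theorem \ref{theo:dim} leads to rigidity. We call the family \emph{algebraic} if $\La$ is an open subset of the smooth locus of an irreducible subvariety of $\mathrm{Hom}(G,\PSL)$ defined over $\Qbar$. Whenever $\Bif$ or the stability locus $\Stab$ is mentioned, the family is assumed to be non-trivial and generally faithful, as in \cite{dd}.

\begin{theo}\label{theo:dichotomy}
Consider an algebraic family with $\Stab\neq\emptyset$, and two measures $\mu,\mu'$ as above.
\begin{enumerate}
\item The transverse dimension of $T_\mu$ equals $\min(2,\dd_\mu)$ at a dense set of points of $\Bif$.
\item There is a dense open subset of $\Bif\cap\{\min(\dd_\mu,\dd_{\mu'})<2\}$, near each point of which either $T_\mu/h_\mu=T_{\mu'}/h_{\mu'}$, or $T_\mu$ and $T_{\mu'}$ are mutually singular.
\item If $T_\mu$ and $T_{\mu'}$ have the same null sets on an open set $O\subset\{\dd_\mu<2\}$, then $T_\mu/h_\mu=T_{\mu'}/h_{\mu'}$ on $O$.
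\end{enumerate}
\end{theo}

This applies for instance to the representation varieties of free groups and surface groups. It is also asked in \cite[\S5.2]{dd} whether $\mu$ can be chosen so that $T_\mu$ is absolutely continuous, or so that $\mathrm{Out}(G)$ preserves its measure class.

\begin{theo}\label{theo:surface}
Let $G$ be the fundamental group of a closed orientable surface of genus at least two. Let $\La$ be the family of its non-elementary representations that lift to $\SL$. For every $\mu$ as above, $T_\mu$ is not absolutely continuous. Moreover there is an automorphism $\phi$ of $G$ such that $T_\mu$ and $\phi^*T_\mu$ are mutually singular on a non-empty open subset of $\Bif$.
\end{theo}

The same analysis settles two further questions from that list.

\begin{theo}\label{theo:boundary}
In every family, $T_\mu$ gives no mass to the set of discrete and faithful representations. In particular it gives no mass to $\partial\Bif$.

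If $\dim\La=1$ and $K\subset\La$ is compact, then almost surely, for all large $n$, every solution $\la\in K$ of $\tr^2\rho_\la(g_1\cdots g_n)=4$ is simple, and $\rho_\la(g_1\cdots g_n)$ is parabolic there.
\end{theo}

Let us be clear about what is not proved. We do not obtain absolute continuity in the region $\dd_\mu>2$. Also, the exact dimension and the dichotomy are obtained on dense sets, and not almost everywhere. The reason lies in the dynamical plane: we rely on the formula $\dim\nu_\la=\min(2,h/2\chi)$, which we take from Rapaport and Ren \cite{rr} at algebraic parameters. Theorem \ref{theo:dim} is sharp wherever that formula holds.

\medskip

The closest earlier results concern random Schr\"odinger operators, whose density of states is the analogue of $T_\mu$. Carmona, Klein and Martinelli \cite{ckm} proved that it has a singular part for strong Bernoulli disorder, and the entropy count behind Theorem \ref{theo:dim}(1) is modeled on theirs. That setting, like the parametric Furstenberg theorem of Gorodetski and Kleptsyn \cite{gk}, depends monotonically on a real parameter. We have neither monotonicity nor self-adjointness, and use estimates on polynomials and Koebe's theorem instead. The exclusion of simultaneous resonances is an idea from localization theory \cite{bg}, and the avalanche principle is due to Goldstein and Schlag \cite{gs}. Our lower bound follows the strategy of Peres and Shmerkin \cite{ps} and of Hochman and Shmerkin \cite{hs} for sums of fractal measures, which combines Marstrand's theorem with the equidistribution of relative scales. The dimension of stationary measures has been studied in \cite{ledrappier,hso,tanaka,rr}, among other works.

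\medskip

The paper is organized as follows. Section \ref{sec:prelim} collects background. In Section \ref{sec:loc} we locate the zeros of random traces and deduce a small-scale description of $T_\mu$. Theorem \ref{theo:dim} is proved in Section \ref{sec:dim}, and the remaining statements in Section \ref{sec:cons}. Section \ref{sec:further} lists some questions. A renewal theorem is deferred to Appendix \ref{app:renewal}.

\section{Preliminaries}\label{sec:prelim}

\subsection{M\"obius transformations}
We put $\infty=[e_1]$ and $0=[e_2]$, and use the distance
$$d([X],[Y])=\frac{|\det(X,Y)|}{\norm X\norm Y}$$
on $\pu$. Points of $\pu$ are identified with unit vectors when convenient. For $A\in\SL$, let $a(A)$ be the direction of the longest axis of the image of the unit ball. For a unit vector $X$,
\begin{equation}\label{eq:axis}
d(A[X],a(A))\le\norm{AX}^{-2},\qquad \norm{AX}\ge\norm A\,d([X],a(A^{-1})).
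\end{equation}

We use the following form of the avalanche principle \cite{gs,dk}. There is an absolute constant $C$ such that, if $\norm{b_i}\ge C/\kappa$ and $\norm{b_ib_{i+1}}\ge\kappa\norm{b_i}\norm{b_{i+1}}$ for all $i$, then $\norm{b_1\cdots b_N}\ge(\kappa/2)^N\prod\norm{b_i}$.

\subsection{Holomorphic families}\label{subs:families}
Let $\DF$ be the set of discrete and faithful parameters. It is closed. By J\o rgensen's inequality \cite{jorgensen}, if $K\subset\DF$ is compact, some neighborhood of the identity contains no $\rho_\la(g)$ with $\la\in K$ and $g\ne1$. By Sullivan's theorem \cite{sullivan}, $\Stab$ is the interior of $\DF$. Hence $\Bif$ is the closure of the open set $\La\setminus\DF$. Recall also that $\supp T_\mu=\Bif$ \cite{dd}.

The slice of $T_\mu$ by a holomorphic disk is the bifurcation current of the restricted family. In local coordinates, for almost every linear projection with one-dimensional fibers, the trace measure is equivalent to the integral of the slices by the fibers. Therefore singularity, mutual singularity and vanishing on a set can all be checked on slices. We normalize $dd^c$ so that $dd^c\log|z|=\delta_0$.

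\subsection{Products of random matrices}
Working locally on $\La$, we lift the elements of $\supp\mu$ holomorphically to $\SL$. A \emph{word} is a finite sequence in $\supp\mu$, and a \emph{random word} has independent letters of law $\mu$. The same symbol $w$ denotes a word and the product of its letters at the current parameter. Its length is $|w|$.

Let $w_n$ be a random word of length $n$. The following estimates hold locally uniformly in $\la$, uniformly in the unit vectors $X,Y$ and the points $x,y$, and also for the reflected walk. See \cite{bl,bq}, and \cite{dd,dk,gkm} for the uniformity in $\la$.
\begin{enumerate}[(a)]
\item For each $\e>0$, the quantities $\log\norm{w_n}$, $\log\norm{w_nX}$ and $\log|\det(Y,w_nX)|$ lie within $\e n$ of $n\chi$, outside an event of probability $Ce^{-cn}$.
\item For some $\alpha>0$, $\Esp\,d(w_nx,w_ny)^\alpha\le Ce^{-cn}d(x,y)^\alpha$.
\item $\Prob(d(w_nx,y)\le r)\le C(r^\alpha+e^{-cn})$.
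\item $\Esp\log\norm{w_{n+1}X}-\Esp\log\norm{w_nX}=\chi+O(e^{-cn})$.
\end{enumerate}
We need three more results.
\begin{enumerate}[(a)]\setcounter{enumi}{4}
\item For each $\e>0$, there are sets of at most $e^{(h+\e)n}$ elements of $G$ whose $\mu^n$-measure tends to $1$ \cite{kv}.
\item If $\dim\La=1$ and $D$ is a disk with $T_\mu(\partial D)=0$, then the number of zeros of $\tr w_n$ in $D$, divided by $n$, tends to $T_\mu(D)$ in probability. This is the first equidistribution theorem of \cite{dd}. Its proof uses neither faithfulness nor non-triviality of the family.
\item Suppose $\rho_\la$ is faithful. If it is discrete \cite{ledrappier,tanaka}, or Zariski dense and defined over $\Qbar$ \cite{rr}, then $\dim\nu_\la=\dim\check\nu_\la=\min(2,h/2\chi(\la))$.
\end{enumerate}
Here $\dim$ is the essential infimum of the lower local dimension.

\subsection{Entropy and dimension}\label{subs:entropy}
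For a finite measure $\pi$ on $\cc$, let $H(\pi;r)$ be the entropy of the normalized measure with respect to the square grid of side $r$, averaged over translations of the grid. The lower and upper entropy dimensions are the lower and upper limits of $H(\pi;r)/\log(1/r)$ as $r\to0$.

When $r/r'$ is a power of two, define the conditional entropy $H(\pi;r'|r)$ in the same way with nested grids. It takes values in $[0,2\log(r/r')]$. On probability measures it is concave, translation invariant and weakly continuous. If two random variables are $O(r')$-close outside an event of probability $\eta$, their conditional entropies differ by $O(1+\eta\log(r/r'))$. If they are also bounded, their entropies at scale $r'$ differ by $O(1+\eta\log(1/r'))$.

\begin{lem}\label{lem:disks}
Let $T$ be a Radon measure on a plane domain. Suppose that every point is the center of arbitrarily small disks $D$, with $T(\partial D)=0$, such that $T|_D$ is zero or has both entropy dimensions in $[s,s']$. Then every non-zero compactly supported measure $\pi\le T$ has both entropy dimensions in $[s,s']$.
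\end{lem}

\begin{proof}
By the Besicovitch covering and differentiation theorems, $\pi$ is a limit in total variation of finite positive combinations of such restrictions. The entropy of a fixed finite mixture is the average of the entropies, up to $O(1)$. The continuity estimate above concludes the proof.
\end{proof}

\section{Localization of the bifurcation current}\label{sec:loc}

In this section $\dim\La=1$ and $T=T_\mu$. We fix a coordinate disk $D$ with $T(\partial D)=0$. We also fix numbers $\chi_0$ and $0<\e\le\chi_0/100$ such that $|\chi-\chi_0|\le\e/2$ on a neighborhood of $\overline{3D}$.

All lengths are measured in terms of a large integer $q$, and we put $m=q^2$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(q^{-A})$ for every $A$. Polynomially many such events can be imposed at once. The positive constants $c,C$ are independent of $q$.

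\subsection{Three lemmas}
The first lemma says that a random word is uniformly hyperbolic on a small disk which is chosen independently of it.

\begin{lem}\label{lem:fixed}
There is $C_0$ with the following property. Fix $z\in\overline D$, a unit vector $p$ and $N\le q^{20}$. Let $g_1\cdots g_N$ be a random word, and $w_j=g_1\cdots g_j$. Then w.o.p., for all $\la\in B_z:=B(z,e^{-C_0q})$ and $i\le j\le N$,
\begin{gather}
\norm{w_i}\le e^{(\chi_0+\e)i+Cq},\qquad \norm{w_jp}\ge e^{(\chi_0-2\e)i-Cq}\norm{g_{i+1}\cdots g_jp},\label{eq:growth}\\
d(w_j(p),a(w_i))\le e^{-2(\chi_0-2\e)i+Cq},\label{eq:conv}
\end{gather}
and $\la\mapsto w_j(p)$ has spherical derivative at most $e^{Cq}$. The same holds for the reflected walk.
\end{lem}

\begin{proof}
Fix $j$. Cut $w_j$ into blocks $b_1,b_2,\dots$ of length $q$, leaving a remainder at the right end. Let $p_i$ be the image of $p$, at the parameter $z$, under the letters to the right of $b_i$, and let $p_0=w_j(p)$. Since $b_i$ is independent of $p_i$, (a) shows that w.o.p., at $z$, each $b_i$ has norm at most $e^{(\chi_0+0.9\e)q}$ and expands $p_i$ by at least $e^{(\chi_0-\e)q}$.

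On $2B_z$ the blocks and the remainder vary by at most $e^{(C-C_0)q}$. Take $C_0$ large. Then, for $\la\in2B_z$, the block $b_i$ expands every direction in $B(p_i,e^{-3\e q})$ by at least $\frac12e^{(\chi_0-\e)q}$. It also maps this ball into the ball of the same radius about $p_{i-1}$. The remainder sends $p$ into the last ball.

By induction we get \eqref{eq:growth}, and $w_j(p)$ stays in $B(p_0,e^{-3\e q})$. Now \eqref{eq:conv} follows from \eqref{eq:axis}, and the bound on the derivative from Cauchy's inequality.
\end{proof}

The second lemma confines the parameters at which a word fails to grow.

\begin{lem}\label{lem:cover}
Let $v$ be a random word with $m\le|v|\le3m$. Then w.o.p.\ $\norm v\le e^{(\chi_0+\e)|v|}$ throughout $D$, and the set
$$\mathcal R(v)=\{\la\in D:\ \norm v<e^{0.9\chi_0|v|}\}$$
is covered by $Cm$ disks of radius $e^{-cm}$ centered in $D$.
\end{lem}

\begin{proof}
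By (a) and Fubini's theorem, w.o.p.\ the inequality $\log\norm v\le(\chi_0+0.9\e)|v|$ holds on $2D$ outside a set of area $e^{-cm}$. Since $\log\norm v\le Cm$ everywhere, the sub-mean value property gives the first claim.

Put $A=e^{0.9\chi_0|v|}$. The entry $v_{11}$ is within $1$ of a Taylor polynomial $P$ of degree $Cm$ on $2D$. Thus $\mathcal R(v)\subset\{|P|\le2A\}$, and the latter set has at most $Cm$ components.

Suppose that a component $K$ meets $D$ and has diameter at least $\eta$. The Green function of $K$ is at most $C(\mathrm{dist}(\cdot,K)/\eta)^{1/2}$. By the Bernstein--Walsh inequality, $|v_{11}|\le CA$ on a disk of radius $\eta/m^2$ contained in $2D$. But by (a), the expected area of $\{|v_{11}|\le CA\}\cap2D$ is $O(e^{-c_0m})$ for some $c_0>0$. With $\eta=e^{-c_0m/4}$, Markov's inequality shows that w.o.p.\ there is no such component.
\end{proof}

We choose these disks as a function of $v$ alone, and call their centers the \emph{centers of $v$}. The third lemma will provide transversality.

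\begin{lem}\label{lem:koebe}
Let $f$ be a rational function and $z\in\cc$. Let $E$ consist of $f(z)$, $f(\infty)$ and the critical values of $f$. If $d(f(\zeta),E)\ge\eta$, then the spherical derivative of $f$ at $\zeta$ is at least $c\eta/|\zeta-z|$, with $c$ absolute.
\end{lem}

\begin{proof}
The inverse branch of $f$ through $\zeta$ is univalent on $B(f(\zeta),\eta/2)$, and omits $z$ and $\infty$. Apply Koebe's one-quarter theorem.
\end{proof}

\subsection{Zeros of a random trace}
Let $w$ be a random word of length $\ell\in[q^4,2q^4]$. Cut it into blocks of length $m$ or $m+1$, all of length $m$ when $\ell=q^4$. View $w$ as a cyclic word, and call \emph{window} a pair of consecutive blocks. Given a window $v$, write the cyclic word as $LvR$, where the lengths of $L$ and $R$ differ by at most one. Put
$$x(\la)=R(\infty),\qquad y(\la)=v^{-1}L^{-1}(0).$$

\begin{prop}\label{prop:trace}
There is $C_1$ such that, for fixed $t\in[-2,2]$, the following holds w.o.p. Every solution $\zeta\in D$ of $\tr w=t$ belongs to $\mathcal R(v)$ for some window $v$. For any such window, rotate the sphere so that $x(\zeta)=0$, and put $B=B(\zeta,e^{-C_1m})$ and $B'=B(\zeta,e^{-3C_1m})$. Then:
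\begin{enumerate}[i.]
\item $|x|,|y|\le1$ on $B$.
\item If $\Delta$ is holomorphic on $B$ and $|\Delta-(x-y)|\le e^{-q^{5/2}}$, then $\Delta$ has exactly one zero in $B'$. This zero is within $O(e^{-q^{5/2}})$ of $\zeta$, and $|\Delta(\la)-\Delta(\la')|\ge|\la-\la'|$ on $B'$.
\item $\zeta$ is a simple solution of $\tr w=t$, and it is the only one in $B'$.
\end{enumerate}
\end{prop}

\begin{proof}
Impose the conclusions of Lemma \ref{lem:cover} on all blocks and windows. If $\la$ lies in no $\mathcal R(v)$, then the avalanche principle applies to the powers of $w$, with $\kappa=e^{-0.23\chi_0m}$ and blocks of norm at least $e^{0.78\chi_0m}$. So $w$ is loxodromic at $\la$, and $\tr w\neq t$. This proves the first assertion.

Now fix a window $v$ and a center $z$ of $v$. There are polynomially many such pairs. The word $W=RL$ is independent of $(v,z)$, so we may impose Lemma \ref{lem:fixed} on $W$ with $p=e_1$ and on $W^{-1}$ with $p=e_2$. On $B_z$, the functions $x$ and $y$ then have spherical derivatives at most $e^{Cq}$ and $e^{Cm}$ respectively. By \eqref{eq:conv}, they are $e^{-c\ell}$-close to
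$$\tilde x=W(\infty)\qquad\text{and}\qquad\tilde y=v^{-1}W^{-1}(0).$$
Let $\zeta\in B(z,e^{-cm})$ be a solution of $\tr w=t$.

\smallskip\noindent\textbf{Step 1.} The points $x(\zeta)$ and $y(\zeta)$ nearly coincide.

Since $\det W=1$, we have $(We_1)(e_1^TW)=W_{11}W-e_2e_2^T$. Hence
\begin{equation}\label{eq:identity}
W_{11}(\tr w-t)=(e_1^TWv)(We_1)+v_{22}-tW_{11}.
\end{equation}
The first term on the right has modulus $\norm{e_1^TWv}\norm{We_1}\,d(\tilde x,\tilde y)$. As $\norm{e_1^TW}=\norm{W^{-1}e_2}$, \eqref{eq:growth} shows that the product of these two norms exceeds $e^{c\ell}|v_{22}-tW_{11}|$ on $B_z$. Therefore $d(x(\zeta),y(\zeta))\le e^{-c\ell}$. If $C_1$ is large, the derivative bounds give \emph{i}.

\smallskip\noindent\textbf{Step 2.} The graphs of $x$ and $y$ are transverse.

Truncating the Taylor series of the vector $v^{-1}L^{-1}e_2$, we get a rational function $f$ of degree $O(\ell)$ with $d(f,y)\le e^{-\ell}$ on $2D$. Let $E$ be the set attached to $f$ and $z$ by Lemma \ref{lem:koebe}. It has $O(\ell)$ elements and is independent of $R$. By (c), w.o.p.\ $d(x(z),E)\ge2e^{-q}$.

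By Step 1, $d(f(\zeta),x(z))\le e^{Cq-cm}$. So Lemma \ref{lem:koebe} gives $|f'(\zeta)|\ge c\,e^{cm-q}$. By Cauchy's inequality on $B$, the same bound holds for $y'(\zeta)$. Since $|x'(\zeta)|\le e^{Cq}$, we conclude that $|(x-y)'(\zeta)|\ge2$.

\smallskip\noindent\textbf{Step 3.} Conclusion.

Let $\Delta$ be as in \emph{ii}. By Cauchy's inequalities, $|\Delta'-(x-y)'(\zeta)|\le1$ on $B'$. Also $|\Delta(\zeta)|\le2e^{-q^{5/2}}$. Then \emph{ii} follows from Rouch\'e's theorem.

On $B$, the first term on the right of \eqref{eq:identity} equals $\varphi\cdot(\tilde x-\tilde y)$. Here $\varphi$ is holomorphic, and its modulus is comparable to the product of the two norms in Step 1. So the right-hand side of \eqref{eq:identity} is $\varphi\Delta$, with $\Delta$ as in \emph{ii}. This proves \emph{iii}.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{theo:boundary}]
Cover $K$ by finitely many disks $D$, and apply Proposition \ref{prop:trace} with $t=\pm2$. The probabilities of failure are summable in the length of the word. So almost surely all solutions are eventually simple. At a parameter where $w=\pm I$, the derivative of $\tr w$ vanishes, because $\det w=1$. Hence simple solutions are parabolic.
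\end{proof}

\subsection{The current at small scales}\label{subs:small}
Let $k$ be a large integer, and put
$$q=\lfloor k^{1/6}\rfloor,\qquad \ell=q^4,\qquad n=k^2,\qquad \delta=e^{-2(\chi_0-3\e)k}.$$
Let $\omega$ be a random word of length $n$, and $p$ an independent uniform point of $\pu$. Cut $\omega$ into \emph{segments} of length $\ell$, and discard those within distance $k^{3/2}$ of its ends.

Suppose a segment $w$ satisfies the conclusions of Proposition \ref{prop:trace} with $t=0$, and that $\tr w$ has at most $(T(D)+1)\ell$ zeros in $D$. To each zero $\zeta$ attach a window $v$, chosen uniformly among those with $\zeta\in\mathcal R(v)$. We call $(\zeta,v)$ a \emph{seed} if $v$ is a subword of $w$ at distance at least $q^3$ from both ends. The law of $w$ and the above conditions are invariant under cyclic permutation of the blocks. So, by (f), the expected number of seeds in a segment is $(T(D)+o(1))\ell$.

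Given a seed, write $\omega=L_*vR_*$. Let $R_j$ be the initial part of $R_*$ that ends $j$ letters after the segment, and define $L_j$ symmetrically. In the coordinate of Proposition \ref{prop:trace}, put
$$X=R_*(\infty),\quad Y=v^{-1}L_*^{-1}(p),\quad X_k=R_k(\infty),\quad Y_k=v^{-1}L_k^{-1}(0),\quad \Delta_k=X_k-Y_k.$$
Let $\theta_r$ be a smooth convolution kernel at scale $r$.

\begin{thm}\label{thm:small}
W.o.p., for every seed, $\Delta_k$ and $X-Y$ have unique zeros $\la_k$ and $\la_*$ in $B'$. They satisfy $1\le|\Delta_k'(\la_k)|\le e^{Cm}$, $|\la_*-\la_k|=O(\delta)$, and
\begin{equation}\label{eq:linear}
\la_*=\la_k-\frac{X(\la_k)-Y(\la_k)}{\Delta_k'(\la_k)}+O(e^{Cm}\delta^2).
\end{equation}
Let $\sigma=\frac1n\Esp\sum_{\mathrm{seeds}}\delta_{\la_*}$, the expectation being restricted to a suitable event of overwhelming probability. Then, for $e^{-Ck}\le r\le e^{-ck}$ with any fixed $c,C$,
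\begin{equation}\label{eq:tv}
\norm{\theta_r*\sigma-\theta_r*(T|_D)}_{L^1}\longrightarrow0\qquad(k\to\infty).
\end{equation}
\end{thm}

\begin{proof}
\textbf{Step 1.} The zeros persist.

For every window $v$ and every center $z$ of $v$, impose Lemma \ref{lem:fixed} on the words $R_*$, $L_*^{-1}$, $R$ and $L^{-1}$, with the boundary points used above. These words are independent of $(v,z)$.

For a seed, $R_*$ and $R$ share their first $q^3$ letters, and likewise on the left. By \eqref{eq:conv}, both $\Delta_k$ and $X-Y$ are $e^{-cq^3}$-close to $x-y$ on $B$, and they are $\delta$-close to each other. Proposition \ref{prop:trace} now gives $\la_k$, $\la_*$ and the first two estimates. Taylor's formula and Cauchy's inequalities on $B$ give \eqref{eq:linear}.

\smallskip\noindent\textbf{Step 2.} Different seeds give different zeros.

For two seeds in the same segment, this follows from \emph{ii} and \emph{iii} in Proposition \ref{prop:trace}. Now let $v,v'$ be windows in different segments, and $z$ a center of $v$. Lemma \ref{lem:fixed}, applied to $v'$, shows that w.o.p.\ $\mathcal R(v')$ is disjoint from $B_z$. So the corresponding seeds are at distance at least $\frac12e^{-C_0q}$.

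\smallskip\noindent\textbf{Step 3.} These zeros account for almost all the mass.

Put $\Phi_n=\Esp\log|\det(p,\omega e_1)|$ and $T_n=\frac1ndd^c\Phi_n$. Then $nT_n$ is the expected counting measure of the solutions of $\omega(\infty)=p$. Each $\la_*$ is such a solution, so Step 2 gives $\sigma\le T_n$.

Since $p$ is uniform, $\Phi_n$ differs from $\Esp\log\norm{\omega e_1}$ by a constant. By (d), $T_n\to T$ weakly. The measure $\sigma$ has mass $T(D)+o(1)$, and it lives in a shrinking neighborhood of $D$. As $T(\partial D)=0$, it follows that $\sigma-T_n|_D\to0$ in total variation.

Finally put $n'=\lfloor k^{3/2}\rfloor$. By (d), $\Phi_n=\Phi_{n'}+(n-n')\chi+O(e^{-cn'})$, and $dd^c\Phi_{n'}$ has mass $O(n')$ on $2D$. Hence
$$\norm{\theta_r*T_n-\theta_r*T}_{L^1(D)}=O(n'/n+r^{-2}e^{-cn'})\longrightarrow0.$$
Using $T(\partial D)=0$ once more, we obtain \eqref{eq:tv}.
\end{proof}

A segment has $O(\ell)$ seeds. Consequently, if an event has probability $\eta$ for each segment, then the corresponding seeds contribute $O(\eta)$ to the mass of $\sigma$. We use this below without comment.

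\section{The dimension of the bifurcation current}\label{sec:dim}

\subsection{The upper bound}
Keep the notation of \S\ref{subs:small}, and assume $T(D)>0$. The point $\la_k$ is a zero of the entry $w'_{11}$, where $w'=L_kvR_k$ is the segment extended by $k$ letters on each side. Up to sign, this function depends only on the element of $G$ represented by $w'$.

By (a), w.o.p.\ $|w'_{11}|\ge1$ at the center of $D$. In that case $w'_{11}$ has $O(k)$ zeros in $2D$, by Jensen's formula. By (e), with probability $1-o(1)$ the element $w'$ lies in a fixed set of cardinality $e^{(h+\e)(2k+\ell)}$.

Thus all but $o(1)$ of the mass of $\sigma$ lies within $O(\delta)$ of a set of $e^{2(h+\e)k+o(k)}$ points. By \eqref{eq:tv},
$$H(T|_D;\delta)\le2(h+\e)k+o(k).$$
So $T|_D$ has upper entropy dimension at most $(h+\e)/(\chi_0-3\e)$. This applies to all sufficiently small disks in any slice. Lemma \ref{lem:disks} and the continuity of $\chi$ give Theorem \ref{theo:dim}(1).

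A non-zero absolutely continuous measure on $\cc$ has entropy dimension $2$. Hence the slices are singular on $\{\dd_\mu<2\}$, and so is $T_\mu$.

\subsection{Sums of two stationary measures}
In this paragraph $\La$ has arbitrary dimension. Let $V$ be the set of non-zero row vectors in $\cc^2$, taken up to sign. For $u\in V$, let $A_u$ be a M\"obius map whose matrix in $\SL$ has second row $u$. It is well defined up to adding a constant, and
$$A_{cu}=c^{-2}A_u,\qquad A_u\circ g=A_{ug}.$$
Let $F_\la(u,u')$ be the law of $A_u(x)+A_{u'}(y)$, where $x$ and $y$ are independent with laws $\nu_\la$ and $\check\nu_\la$. It is defined up to translation.

\begin{prop}\label{prop:sum}
Suppose $\rho_{\la_0}$ is Zariski dense, and let $s=\min(2,\dim\nu_{\la_0}+\dim\check\nu_{\la_0})$. For every small $\e>0$ there are an integer $M$, a number $a>0$ and a neighborhood $U$ of $\la_0$ such that
$$H\big(F_\la(u,u');2^{-M}r\,\big|\,r\big)\ge(s-3\e)M\log2$$
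whenever $\la\in U$, $r>0$ and $\norm u,\norm{u'}\le a\,r^{-1/2}$.
\end{prop}

\begin{proof}
By scaling we may take $r=1$. Put
$$e_\la(u,u')=\frac{H(F_\la(u,u');2^{-M}|1)}{M\log2}.$$
This is a continuous function of $(\la,u,u')$. Run the walk $u\mapsto ug$ from $u$, and independently the reflected walk from $u'$. Stop them at finite stopping times, at points $\tilde u$ and $\tilde u'$. By stationarity and concavity,
\begin{equation}\label{eq:stop}
e_\la(u,u')\ge\Esp\,e_\la(\tilde u,\tilde u').
\end{equation}
Let $K\ge2$ bound the norms of the letters near $\la_0$, and let $\mathcal A=\{1\le\norm u\le K\}$. In Steps 1 and 2 the parameter is $\la_0$.

\smallskip\noindent\textbf{Step 1.} Most relative scales are good. Precisely, given $\eta>0$, there is $M$ with the following property: for every unit vector $u$ and every $u'\in\mathcal A$, the set of $c\in\cc$ with $1\le|c|\le K$ and $e(cu,u')\le s-\e$ has area at most $\eta$.

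Fix $s-\e/2<s'<s$. Restrict $\nu$ and $\check\nu$ to sets of nearly full measure on which they satisfy Frostman bounds, with exponents whose sum exceeds $s'$. Remove also small balls of fixed radius about the poles of $A_u$ and $A_{u'}$. We can do this so that the product of the restricted measures has mass at least $1-\e/8$.

The image of this product under $(A_u,A_{u'})$ has bounded diameter and bounded $s'$-energy, uniformly in $u,u'$. Since $s'<2$,
$$\int_{1\le|c|\le K}|c^{-2}z_1+z_2|^{-s'}\,d\,\mathrm{area}(c)\le C\norm{(z_1,z_2)}^{-s'}.$$
So, outside a set of $c$ of area $\eta$, the projection of this image under $c^{-2}z_1+z_2$ has $s'$-energy at most $C/\eta$. Its conditional entropy between the scales $1$ and $2^{-M}$ is then at least $s'M\log2-O_\eta(1)$. Concavity gives the claim for large $M$.

\smallskip\noindent\textbf{Step 2.} The relative scale equidistributes.

Start from small vectors $u,u'$, and stop each walk when its norm first reaches $1$. Then $\tilde u,\tilde u'\in\mathcal A$. The law of $\tilde u$ is dominated by the Green measure $\mathsf G_u$, which is the sum of the laws of $uw_j$ over $j\geq0$.

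By Proposition \ref{prop:renewal}, $\mathsf G_u(\mathcal A)$ is bounded, and every cluster value $\mathsf G$ of $\mathsf G_u$ as $u\to0$ is $\cc^*$-invariant. By Step 1, for each $u'\in\mathcal A$,
$$\mathsf G\{u\in\mathcal A:\ e(u,u')\le s-\e\}\le C\eta,$$
where $C$ is independent of $\eta$ and $M$. The set $\{e\le s-\e\}\cap\mathcal A^2$ is compact. It follows that there is $a>0$ such that $\Prob(e(\tilde u,\tilde u')\le s-\e)\le2C\eta$ whenever $\norm u,\norm{u'}\le a$. For small $\eta$, \eqref{eq:stop} gives $e_{\la_0}(u,u')\ge s-2\e$ for all such $u,u'$.

\smallskip\noindent\textbf{Step 3.} Varying the parameter.

By continuity, $e_\la\ge s-3\e$ on the compact set $\{a/K\le\norm u,\norm{u'}\le a\}$, for all $\la$ in some neighborhood $U$ of $\la_0$. For smaller vectors, stop each walk when its norm first reaches $a/K$, and use \eqref{eq:stop}.
\end{proof}

\subsection{The lower bound}
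Let $U$ and $s$ be as in Proposition \ref{prop:sum}. Take a slice in $U$, and a small disk $D$ in this slice as in Section \ref{sec:loc}, with $T(D)>0$. Given a small $r$, choose $k$ so that $r$ is comparable to $e^{-2(\chi_0+2\e)k}$. Since $\e\le\chi_0/100$, the error term in \eqref{eq:linear} is $O(r^{3/2})$.

Condition on a segment, on one of its seeds, and on the $k$ letters on each side. These data determine $\la_k$, $\Delta_k$, $R_k$ and $L_k$. At the parameter $\la_k$,
$$X=R_k(x'),\qquad Y=v^{-1}L_k^{-1}(y'),$$
where $x'$ and $y'$ are the images of $\infty$ and $p$ under the remaining letters. These letters are independent of the data, and there are at least $k^{3/2}-k$ of them on each side. By (b), we can couple $x',y'$ with independent points $\hat x,\hat y$, of laws $\nu_{\la_k}$ and $\check\nu_{\la_k}$, so that w.o.p.\ the errors are at most $e^{-ck^{3/2}}$.

Now \eqref{eq:linear} reads, w.o.p.,
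$$\la_*=\mathrm{const}+A_u(\hat x)+A_{u'}(\hat y)+O(r^{3/2}),$$
where the constant and the vectors $u,u'$ depend only on the data. By \eqref{eq:growth}, w.o.p.\
$$\norm u\le|\Delta_k'(\la_k)|^{1/2}\norm{R_k}\le e^{(\chi_0+\e)k+o(k)}\le a\,r^{-1/2},$$
and likewise for $u'$.

So, up to a mass $o(1)$ and a displacement $O(r^{3/2})$, the measure $\sigma$ is a mixture of translates of measures $F_{\la_k}(u,u')$. Proposition \ref{prop:sum} applies to each of them at every scale below $r$. Sum over the scales between $r$ and $r^{3/2}$, and use concavity and \eqref{eq:tv}. We get
$$H(T|_D;r^{3/2})-H(T|_D;r)\ge(s-3\e-o(1))\cdot\tfrac12\log(1/r).$$
This holds for all small $r$. Summing along $r,r^{2/3},r^{4/9},\dots$ shows that $T|_D$ has lower entropy dimension at least $s-3\e$. By Lemma \ref{lem:disks}, Theorem \ref{theo:dim}(2) follows.

The last assertion of Theorem \ref{theo:dim} follows from (1), (2) and (g). \qed

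\section{Dependence on the measure, and discrete representations}\label{sec:cons}

\subsection{Discrete representations carry no mass}
We prove the first part of Theorem \ref{theo:boundary}. By slicing, we may assume $\dim\La=1$. Keep the notation of \S\ref{subs:small}, let $K=\DF\cap\overline D$, and fix a small $\eta>0$. By \eqref{eq:tv}, it is enough to show that the $2e^{-k}$-neighborhood of $K$ has $\sigma$-mass $O(\eta)+o(1)$. The idea is that, at a parameter near $\la_*$, the two halves of the word follow the same geodesic. This produces too many bounded elements for a discrete group.

Fix a seed $(\zeta,v)$, and put $N=q^5$. For $j\le N$, the point $X^j=R_j^{-1}(X)$ depends only on the letters after $R_j$. Call $j$ \emph{good} if $d(X^j,R_j^{-1}(\infty))\ge\beta$ at the parameter $\zeta$. Define good indices on the left in the same way. By (c) and Markov's inequality, we can choose $\beta=\beta(\eta)$ so that, given the seed, with probability at least $1-\eta$ at most $\eta N$ indices are not good. Suppose this is the case. Impose also Lemma \ref{lem:fixed}, at the centers of $v$, on the words read in both directions from each of these positions and not containing $v$.

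Suppose that $\la\in K$ is within $2e^{-k}$ of $\la_*$, and work at the parameter $\la$. By Lemma \ref{lem:fixed}, the points $X^j$ and $R_j^{-1}(\infty)$ have moved by $o(1)$ since $\zeta$, and the second one is $o(1)$-close to $a(R_j^{-1})$. So, for good $j$, \eqref{eq:axis} gives $\norm{R_jX^j}\ge\frac\beta2\norm{R_j}$.

Let $o\in\mathbb H^3$ be the point fixed by $\mathrm{SU}(2)$. The last inequality means that $R_jo$ is within $O_\eta(1)$ of the ray $[o,X)$. Likewise, for good $i$, the point $v^{-1}L_i^{-1}o$ is within $O_\eta(1)$ of the ray $[v^{-1}o,Y)$. Now $d(X,Y)\le e^{-k/2}$ and $v^{-1}o$ is within $O(m)$ of $o$. So the two rays stay within distance $2$ of each other between the heights $O(m)$ and $k/3$, where heights are measured by Busemann functions vanishing at $o$.

Both orbit paths have bounded steps. By \eqref{eq:growth}, they go from height $O(\ell)$ to height at least $\chi_0N$. For each path, the heights of the good points are therefore $O(1)$-dense in $[0,\chi_0N]$, outside a set of length $O(\eta N+\ell)$. If $\eta$ is small, we find $cN$ values of $j$ for which some $i\le N$ satisfies
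$$\norm{L_ivR_j}\le C(\eta).$$

On the other hand, (c) shows that a random word of length $q$ represents a given element of $G$ with probability at most $Ce^{-cq}$. So w.o.p.\ the words $L_ivR_j$ and $L_{i'}vR_{j'}$ represent different elements whenever $j'\ge j+q$. We obtain $cN/q$ elements of $G$ whose norm at $\la$ is at most $C(\eta)$. For large $q$ this contradicts the uniform discreteness recalled in \S\ref{subs:families}. Thus $T(K\cap D)=0$.

Finally $\partial\Bif\subset\overline{\Stab}\subset\DF$, which completes the proof of Theorem \ref{theo:boundary}. \qed

\subsection{The dichotomy}
Call a parameter \emph{special} if the representation is faithful, Zariski dense and defined over $\Qbar$.

\begin{lem}\label{lem:special}
In an algebraic family with $\Stab\ne\emptyset$, special parameters are dense.
\end{lem}

\begin{proof}
If a representation preserves a circle, all its squared traces are real. Since the family is non-trivial, such parameters are nowhere dense. So it suffices to find a faithful algebraic parameter in a given open set $O$.

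Choose algebraic points $p_1\in O$ and $p_2\in\Stab$, and an irreducible algebraic curve through them in the variety. On the normalization of this curve, choose a non-constant rational function $\varphi$ vanishing at points above $p_1$ and $p_2$. We may take all of this defined over a number field $K$. By Hilbert's irreducibility theorem, there are arbitrarily small $t\in K$ for which $\varphi^{-1}(t)$ is a single Galois orbit. This orbit meets both $O$ and $\Stab$. Stable representations are faithful, and faithfulness is invariant under Galois conjugation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:dichotomy}]
The interior of $\Bif$ is dense in $\Bif$, so (1) follows from Lemma \ref{lem:special} and Theorem \ref{theo:dim}.

Let $\la_0$ be a special parameter at which $\min(2,\dd_\mu)\ne\min(2,\dd_{\mu'})$. We claim that $T_\mu$ and $T_{\mu'}$ are mutually singular near $\la_0$. By Theorem \ref{theo:dim}, on a neighborhood of $\la_0$ their transverse dimensions lie in disjoint intervals. So, on any disk in this neighborhood, no non-zero measure is dominated by both slices. The slices are therefore mutually singular, and the claim follows from \S\ref{subs:families}.

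Now let $O$ be a non-empty open subset of $\La$ contained in $\Bif\cap\{\min(\dd_\mu,\dd_{\mu'})<2\}$. If $\dd_\mu=\dd_{\mu'}$ on $O$, then $\chi_\mu/h_\mu=\chi_{\mu'}/h_{\mu'}$ there, and the normalized currents coincide. Otherwise, by continuity and Lemma \ref{lem:special}, $O$ contains a point $\la_0$ as in the claim. This proves (2).

Under the hypothesis of (3) the second alternative cannot occur, since both currents have support $\Bif$. So the normalized currents coincide on $O\cap\mathrm{Int}(\Bif)$. The rest of $O$ lies in $\DF$, where both vanish by Theorem \ref{theo:boundary}.
\end{proof}

\subsection{Surface groups}
Let $G$ and $\La$ be as in Theorem \ref{theo:surface}. This family is algebraic and contains the quasi-Fuchsian representations. The group $\mathrm{Aut}(G)$ acts on $\La$ and preserves $\Bif$.

\begin{lem}\label{lem:twist}
If $O\subset\Bif$ is a non-empty open subset of $\La$, then $\chi$ is unbounded on the $\mathrm{Aut}(G)$-orbit of $O$.
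\end{lem}

\begin{proof}
Suppose it is bounded. Let $\rho\in O$, and let $\gamma$ be a simple closed curve such that $\rho(\gamma)$ is loxodromic, with eigenvalue $\tau$, $|\tau|>1$. Let $(\rho_z)_{z\in\cc^*}$ be the complex twist deformation along $\gamma$, with $\rho_1=\rho$. The Dehn twist acts on it by $z\mapsto\tau z$.

The function $f(z)=\chi(\rho_z)$ is subharmonic, and $0\le f\le C(1+|\log|z||)$. It is bounded on $\bigcup_{j\in\mathbb Z}\tau^jD$, where $D$ is a small disk about $1$. As $j\to\pm\infty$, every cluster value of $f(\tau^jz)/|j|$ is a bounded subharmonic function on $\cc^*$, hence a constant. It vanishes on $D$, so it is zero. The circular means of $f$ are therefore sublinear in $\log|z|$. Being convex, they are constant. So $f$ is harmonic and non-negative on $\cc^*$, hence constant.

Thus $\chi$ is invariant under the twist flows, and under conjugation. The twist vector fields are the Hamiltonian vector fields of the traces of simple closed curves \cite{goldman}, and these traces generate the coordinate ring of the character variety \cite{gx}. So at a generic point finitely many of them, with loxodromic holonomy, span the tangent space. It follows that $\chi$ is constant on an open subset of $O$. This contradicts $\supp T_\mu=\Bif$.
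\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:surface}]
By the lemma, there is a relatively compact non-empty open set $O\subset\Bif$ on which $\dd_\mu<2$. There $T_\mu$ is non-zero and singular, by Theorem \ref{theo:dim}.

By the lemma again, there is $\phi\in\mathrm{Aut}(G)$ such that $\chi(\rho\circ\phi)>\chi(\rho)$ for all $\rho$ in a non-empty open subset of $O$. The function $\rho\mapsto\chi(\rho\circ\phi)$ is the Lyapunov exponent of $\phi_*\mu$, which has the same entropy as $\mu$. So $\dd_{\phi_*\mu}<\dd_\mu<2$ on this open set. The claim in the proof of Theorem \ref{theo:dichotomy} gives the conclusion.
\end{proof}

\section{Further comments}\label{sec:further}

\subsection{The formula at all parameters}
Kittle and Kogler \cite{kk} and OpenAI \cite{openai} have recently proved the entropy formula for self-similar measures on the line without any separation hypothesis. Suppose that the analogous statement (g) holds at every faithful Zariski dense parameter. Then Theorem \ref{theo:dim} gives the transverse dimension at all these parameters, in arbitrary holomorphic families. No change in the above arguments is needed.

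\subsection{Open questions}

\subsubsection{} Is $T_\mu$ absolutely continuous on $\{\dd_\mu>2\}$? Our two-scale estimate loses $o(\log(1/r))$ in entropy. A version of Proposition \ref{prop:renewal} with an exponential rate would be a natural first step toward removing this loss.

\subsubsection{} If $\chi_\mu/h_\mu=\chi_{\mu'}/h_{\mu'}$ on an open subset of $\Bif$, does this identity hold on all of $\La$?

\subsubsection{} Do the results extend to measures with an exponential moment? This would cover the canonical currents defined by Brownian motion in \cite[\S5.1]{dd}.

\appendix

\section{A renewal theorem}\label{app:renewal}

Fix a Zariski dense representation. For $u\in V$, let $\mathsf G_u=\sum_{j\ge0}\mathrm{law}(uw_j)$. The following statement is a variant of the classical renewal theorems for linear walks (see \cite{glp}). We need to keep track of arguments as well as moduli, so we include the standard spectral proof.

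\begin{prop}\label{prop:renewal}
For each $K>1$, the mass $\mathsf G_u\{r\le\norm{\cdot}\le Kr\}$ is bounded uniformly in $u$ and $r$. Every vague cluster value $\mathsf G$ of $\mathsf G_u$ as $u\to0$ is invariant under $\cc^*$.
\end{prop}

\begin{proof}
After a first visit to the shell, the walk is in the shell $j$ steps later with probability at most $Ce^{-cj}$, by (a). This gives the bound. Let $P\varphi(u)=\Esp\varphi(ug)$. Since $\mathsf G_uP=\mathsf G_u-\delta_u$, we have $\mathsf GP=\mathsf G$.

For $\tau\in\mathbb R$ and $j\in\mathbb Z$, put $\kappa(c)=|c|^{i\tau}(c/|c|)^{2j}$. The functions on $V$ with $\varphi(cu)=\kappa(c)\varphi(u)$ are determined by their restrictions to the unit sphere. Let $\mathcal H_j$ be the space of those restrictions that are $\alpha$-H\"older. Then $P$ induces an operator $P_\tau$ on $\mathcal H_j$, which depends analytically on $\tau$ and does not increase the uniform norm. By (b), for some $n_0$,
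$$\norm{P_\tau^{n_0}\varphi}_{C^\alpha}\le\tfrac12\norm\varphi_{C^\alpha}+C_{\tau,j}\norm\varphi_\infty.$$
So the essential spectral radius of $P_\tau$ is less than $1$ \cite{hennion}.

Suppose $P\varphi=\varphi$ for a non-zero continuous $\kappa$-homogeneous function $\varphi$. The set of lines on which $|\varphi|$ is maximal is closed and $G$-invariant, and $\varphi(ug)=\varphi(u)$ on these lines. This set contains the eigenlines of all loxodromic elements, so $\kappa$ is trivial on their eigenvalues. For a Zariski dense group, these eigenvalues generate a dense subgroup of $\cc^*/\{\pm1\}$ \cite{gr}. Hence $1-P_\tau$ is invertible on $\mathcal H_j$ unless $(\tau,j)=(0,0)$.

Let $\varphi\in\mathcal H_j$ and $b\in C_c^\infty(\mathbb R)$, with $b$ vanishing near $0$ if $j=0$. Put
$$\psi(u)=\int b(\tau)\norm u^{i\tau}\varphi\Big(\frac u{\norm u}\Big)d\tau,\qquad
\tilde\psi(u)=\int b(\tau)\norm u^{i\tau}\big((1-P_\tau)^{-1}\varphi\big)\Big(\frac u{\norm u}\Big)d\tau.$$
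Both functions decay faster than any power of $|\log\norm u|$, and $\psi=(1-P)\tilde\psi$. Therefore $\mathsf G(\psi)=0$.

The image of $\varphi(u/\norm u)\,\mathsf G$ under $\log\norm u$ is thus a translation-bounded measure on $\mathbb R$. Its Fourier transform vanishes if $j\ne0$, and is supported at the origin if $j=0$. So this measure is zero in the first case, and a multiple of Lebesgue measure in the second. This is the required invariance.
\end{proof}

\end{document}
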